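\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\fock}[1]{\mathcal{F}^2_{#1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\re}{Re}

\title[Beurling densities along curves]{Multiple sampling and interpolation in weighted Fock spaces of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

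\begin{document}

\begin{abstract}
We give necessary conditions and sufficient conditions for sampling and interpolation with derivatives on arbitrary separated subsets of $\bC^n$, in terms of Beurling densities measured along complex curves. The two sets of conditions differ only by a shift of $n-1$ in the multiplicities, and this shift is optimal.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results and context}

Let $\phi:\bC^n\to\bR$ be a function whose complex Hessian lies between two positive multiples of the identity. It defines the \emph{weighted Fock space}
\[
\fock{\phi}:=\Big\{f \text{ entire}:\ \norm{f}_\phi^2:=\int_{\bC^n}|f|^2e^{-\phi}\,dV<\infty\Big\}.
\]
Given a discrete set $\Lambda$ and a bounded function $m:\Lambda\to\bN$, consider the derivatives of $f$ of order less than $m(\lambda)$ at each $\lambda\in\Lambda$. The \emph{sampling} problem asks whether these data determine $f$ stably. The \emph{interpolation} problem asks whether they can be prescribed freely.

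For $n=1$ both problems are solved by Beurling densities. For Gaussian weights this is due to Lyubarskii, Seip and Wallst\'en \cite{Lyu,Seip,SW}, and to Brekke and Seip \cite{BS} in the presence of multiplicities. General weights were treated by Berndtsson, Ortega-Cerd\`a and Seip \cite{BO,OS}, and general weights with multiplicities by Escudero, Haimi and Romero \cite{EHR}.

For $n\geq2$, the number of points per unit volume still gives necessary conditions \cite{Lin,GHOR}, but no sufficient ones. A subset of a complex line has density zero and need not be interpolating, and there are lattices of supercritical density that are not sampling \cite{GL,RUZ}. Sufficient conditions have been derived from the mutual distances of the points \cite{MT}, from hypersurfaces that contain the set \cite{OSV}, and, for lattices, from Seshadri constants of the quotient torus \cite{LW,LTW}. To our knowledge, no geometric quantity has been shown to determine the Gaussian weights for which a general set is interpolating or sampling, even up to a factor depending on $n$.

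In this article we show that the points should be counted on \emph{complex curves}. Let $d^+(\Lambda)$ be the largest number of points of $\Lambda$ per unit area that can be found on pieces of algebraic curves with short boundary (the precise definition is in Section \ref{sec_def}). For a separated set, a constant multiplicity $m$ and the weight $\alpha\pi|z|^2$, our main theorem reads
\begin{equation}\label{eq_intro_int}
\alpha>(m+n-1)\,d^+(\Lambda)\ \Longrightarrow\ \text{interpolation}\ \Longrightarrow\ \alpha>m\,d^+(\Lambda).
\end{equation}
Thus, up to the factor $1+(n-1)/m$, concentration on curves is the only obstruction to interpolation. For sampling we use a lower density $d^-(\Lambda)$, defined by Jensen sums on analytic discs, and prove
\begin{equation}\label{eq_intro_samp}
\alpha<m\,d^-(\Lambda)\ \Longrightarrow\ \text{sampling}\ \Longrightarrow\ \alpha<(m+n-1)\,d^-(\Lambda).
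\end{equation}
Both results hold for general weights and variable multiplicities. For $n=1$ they are equivalences, and reduce to the theorems of \cite{EHR} for separated sets. We also show that the usual lower Beurling density $b^-(\Lambda)$ does give a sufficient condition, once concentration on curves is taken into account:
\begin{equation}\label{eq_intro_vol}
m\,b^-(\Lambda)>n!\,\alpha\,d^+(\Lambda)^{n-1}\ \Longrightarrow\ \text{sampling}.
\end{equation}

For $n\geq2$ and a fixed multiplicity, \eqref{eq_intro_int} and \eqref{eq_intro_samp} are not equivalences. This gap cannot be closed by a better use of the same densities: the appendix shows that all five implications above are sharp.

The model for \eqref{eq_intro_int} comes from algebraic geometry. Seshadri's criterion measures positivity at a point of a projective manifold by comparing the degrees and multiplicities of curves \cite{Laz}, and Demailly showed that this quantity governs the separation of jets \cite{Dem1}. That theory does not transfer directly to our setting. There are infinitely many points, all estimates must be uniform, and intersection numbers are not available. Even when $\Lambda$ is a lattice, the torus $\bC^n/\Lambda$ may contain no curve at all.

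\subsection{Motivation}

One source of interest is time-frequency analysis. Under the Bargmann transform, sampling and interpolation for the weight $\pi|z|^2$ correspond to the frame and Riesz sequence properties, in $L^2(\bR^n)$, of the time-frequency shifts along $\Lambda$ of the Hermite functions of degree less than $m$. For example, a Gaussian Gabor system on a separated set is a Riesz sequence if $d^+<1/n$, and only if $d^+<1$. It is a frame if $b^->n!\,(d^+)^{n-1}$. No lattice structure is required.

A second motivation is to understand the reach of the $\dbar$-method. The usual way to prove an interpolation theorem is to construct a plurisubharmonic weight with logarithmic poles on $\Lambda$ \cite{BO,MT,LW}. Corollary \ref{coro} says exactly when such a weight exists.

\subsection{Organization and technical overview}

Section \ref{sec_def} contains the definitions and main statements, and Section \ref{sec_local} collects local estimates. The central step is in Section \ref{sec_min}. There we show that a function whose Levi form is positive on average along large pieces of algebraic curves is close to a plurisubharmonic function. The curves used in the proof are produced by the Monge--Amp\`ere currents of the envelope of the function, and the estimate is closed by a capacity argument in the manner of Ko{\l}odziej \cite{Kol}. Test currents of a similar kind appear in the duality theorems of \cite{BDPP,WN}.

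Sections \ref{sec_suf} and \ref{sec_nec} treat the sufficient and the necessary conditions. The shift by $n-1$ enters as in the work of Bombieri \cite{Bom} and Waldschmidt \cite{Wal} on the degrees of hypersurfaces. The proof of \eqref{eq_intro_samp} is softer than that of \eqref{eq_intro_int}, and rests on Poletsky's disc formula \cite{Pol,LS}. The main results are assembled in Section \ref{sec_main}. Appendix \ref{sec_opt} contains the examples.

\section{Definitions and main results}\label{sec_def}

\subsection{Notation}

We write $B(z,r)$ for open balls, $dV$ for Lebesgue measure, and $|E|$ for the measure of a set $E\subset\bC^n$. We abbreviate plurisubharmonic to psh, and set
\[
d^c:=\tfrac{1}{4\pi i}(\partial-\dbar),\qquad \beta:=dd^c|z|^2,\qquad r_z(w):=(1+|w-z|^2)^{1/2}.
\]
On a complex curve, $\pi\beta$ is the area form. Note that $0\leq dd^cr_z\leq\beta$.

The constants implied by $\lesssim$ may depend on the data and on parameters fixed earlier in an argument. They never depend on the center of a ball, nor on a large radius $R$ unless this is stated.

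\subsection{Weights and sets with multiplicities}

A \emph{weight} is a function $\phi\in C^2(\bC^n)$ with $c\beta\leq dd^c\phi\leq C\beta$ for some $c,C>0$. A \emph{set with multiplicities} $(\Lambda,m)$ consists of a set $\Lambda\subset\bC^n$ and a bounded function $m:\Lambda\to\bN=\{1,2,\dots\}$. We always assume that $\Lambda$ is \emph{separated}, and fix $\rho\in(0,1]$ such that the balls $B(\lambda,4\rho)$ are disjoint. We write
\[
B_\lambda:=B(\lambda,\rho),\qquad m^+:=m+n-1.
\]

\subsection{Interpolating sets and sampling sets}

Let $J_\lambda f$ be the jet of $f$ at $\lambda$ formed by the derivatives of order less than $m(\lambda)$, and let $Jf:=(J_\lambda f)_{\lambda\in\Lambda}$. The norm of a family $a=(a_\lambda)$ of such jets is given by
\[
|a_\lambda|_\phi^2:=\inf\Big\{\int_{B_\lambda}|g|^2e^{-\phi}\,dV:\ g\text{ holomorphic},\ J_\lambda g=a_\lambda\Big\},\qquad \norm{a}_\phi^2:=\sum_{\lambda}|a_\lambda|_\phi^2.
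\]
Clearly $\norm{Jf}_\phi\leq\norm{f}_\phi$. We call $(\Lambda,m)$ \emph{sampling} for $\fock\phi$ if $\norm{f}_\phi\lesssim\norm{Jf}_\phi$ for all $f\in\fock\phi$. We call it \emph{interpolating} if every $a$ of finite norm equals $Jf$ for some $f\in\fock\phi$. In that case $f$ can be chosen with $\norm{f}_\phi\lesssim\norm{a}_\phi$, by the open mapping theorem.

If the coefficients of $dd^c\phi$ have sufficiently many bounded derivatives, then Lemma \ref{lem_local} below, interior elliptic estimates and Leibniz's rule give
\[
|J_\lambda f|^2_\phi\asymp\sum_{|I|<m(\lambda)}\big|e^{\phi}\partial^I(e^{-\phi}f)(\lambda)\big|^2e^{-\phi(\lambda)}.
\]
These are the covariant derivatives used in \cite{EHR}. The definition above avoids any extra smoothness.

\subsection{Beurling densities along curves}

A \emph{piece of curve} is a compact region $\Sigma$ with smooth boundary in a smooth algebraic curve of $\bC^n$. Its area is $|\Sigma|$ and the length of its boundary is $|\partial\Sigma|$. Following Lelong, we count the points of $\Lambda$ on $\Sigma$ at resolution $\delta$ by
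\[
\mathcal N_\delta(\Sigma):=\sum_{\lambda\in\Lambda}m(\lambda)\frac{|\Sigma\cap B(\lambda,\delta)|}{\pi\delta^2}=\int_\Sigma\nu_\delta\,\beta,\qquad \nu_\delta:=\delta^{-2}\sum_{\lambda\in\Lambda}m(\lambda)1_{B(\lambda,\delta)}.
\]
For a fixed piece whose boundary avoids $\Lambda$, this tends to $\sum_{\lambda\in\Lambda\cap\Sigma}m(\lambda)$ as $\delta\to0$. The \emph{upper density} is
\begin{equation}\label{eq_upper}
D^+_\phi(\Lambda,m):=\limsup_{\delta\to0}\ \limsup_{|\partial\Sigma|/|\Sigma|\to0}\ \frac{\mathcal N_\delta(\Sigma)}{\int_\Sigma dd^c\phi}.
\end{equation}

A \emph{disc} centered at $z$ is a holomorphic map $\xi$ from a neighborhood of $\{|\zeta|\leq1\}$ to $\bC^n$ with $\xi(0)=z$. Its Nevanlinna counting and characteristic functions are
\[
N(\xi):=\sum_{|\zeta|<1,\ \xi(\zeta)\in\Lambda}m(\xi(\zeta))\ord_\zeta(\xi)\log\frac1{|\zeta|^2},\qquad
T_\phi(\xi):=\int_0^1\phi(\xi(e^{2\pi is}))\,ds-\phi(z).
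\]
Here $\ord_\zeta(\xi)$ is the order of vanishing of $\xi-\xi(\zeta)$ at $\zeta$, and $N(\xi)=\infty$ if $z\in\Lambda$. The \emph{lower density} is
\begin{equation}\label{eq_lower}
D^-_\phi(\Lambda,m):=\lim_{R\to\infty}\ \inf_{z\in\bC^n}\ \sup_\xi\ \frac{N(\xi)}{T_\phi(\xi)+1/R},
\end{equation}
where $\xi$ runs over the discs centered at $z$ that map the closed unit disc into $B(z,R)$. The expression under the limit increases with $R$.

Both densities increase with $m$, and $D^\pm_{s\phi}(\Lambda,km)=(k/s)D^\pm_\phi(\Lambda,m)$. The quantities in the introduction are
\[
d^\pm(\Lambda):=D^\pm_{\pi|z|^2}(\Lambda,1),\qquad b^-(\Lambda):=\liminf_{R\to\infty}\inf_{z\in\bC^n}\frac{\#(\Lambda\cap B(z,R))}{|B(z,R)|}.
\]

\subsection{Main results}

Let $\phi$ be a weight and $(\Lambda,m)$ a separated set with multiplicities.

\begin{theoremA}
If $D^+_\phi(\Lambda,m+n-1)<1$, then $(\Lambda,m)$ is interpolating for $\fock\phi$. Conversely, if $(\Lambda,m)$ is interpolating for $\fock\phi$, then $D^+_\phi(\Lambda,m)<1$.
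\end{theoremA}

\begin{theoremB}
If $D^-_\phi(\Lambda,m)>1$, then $(\Lambda,m)$ is sampling for $\fock\phi$. Conversely, if $(\Lambda,m)$ is sampling for $\fock\phi$, then $D^-_\phi(\Lambda,m+n-1)>1$.
\end{theoremB}

\begin{theoremC}
Let $m$ be constant and $\phi(z)=\alpha\pi|z|^2$. If $m\,b^-(\Lambda)>n!\,\alpha\,d^+(\Lambda)^{n-1}$, then $(\Lambda,m)$ is sampling for $\fock\phi$.
\end{theoremC}

The upper density also has an exact analytic meaning. A psh function $u$ on $\bC^n$ is called a \emph{singular weight} for $(\Lambda,m,\phi)$ if, for some constant $C$,
\begin{equation}\label{eq_sing}
\begin{aligned}
|u-\phi|&\leq C&&\text{outside }\textstyle\bigcup_\lambda B(\lambda,2\rho),\\
u-\phi&\leq m(\lambda)\log|z-\lambda|^2+C&&\text{on each }B(\lambda,3\rho).
\end{aligned}
\end{equation}

\begin{coro}\label{coro}
The following are equivalent.
\begin{enumerate}
\item[(i)] $D^+_\phi(\Lambda,m)<1$.
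\item[(ii)] $(\Lambda,km)$ is interpolating for $\fock{k\phi}$ for some, or for all large, $k\in\bN$.
\item[(iii)] There is a singular weight for $(\Lambda,m,t\phi)$ for some $t<1$.
\end{enumerate}
\end{coro}

\section{Local estimates and stability}\label{sec_local}

The following fact replaces the Riesz decomposition in several variables; see \cite{Lin}.

\begin{lemma}\label{lem_local}
If $p\in C^2$ and $-M\beta\leq dd^cp\leq M\beta$ on $B(z,2R)$, then there is a holomorphic function $h$ on $B(z,R)$ with $|p-2\re h|\leq C_nMR^2$.
\end{lemma}

In particular, $|f(z)|^2e^{-\phi(z)}\lesssim\int_{B(z,r)}|f|^2e^{-\phi}\,dV$ for holomorphic $f$ and fixed $r$. We use two further standard results; see \cite{Hor,OT,Dem3}. Let $B$ be a ball or $\bC^n$, and let $\Phi$ be psh on $B$.
\begin{itemize}
\item \emph{H\"ormander's estimate.} If $dd^c\Phi\geq\gamma\beta$ and $g$ is a $\dbar$-closed $(0,1)$-form, then $\dbar v=g$ has a solution with $\int_B|v|^2e^{-\Phi}\leq\gamma^{-1}\int_B|g|^2e^{-\Phi}$, provided the right side is finite.
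\item \emph{Ohsawa--Takegoshi extension.} If $B=B(z,R)$ and $\Phi(z)>-\infty$, there is a holomorphic $F$ with $F(z)=1$ and $\int_B|F|^2e^{-\Phi}\leq C_nR^{2n}e^{-\Phi(z)}$.
\end{itemize}
We also note that a holomorphic function $F$ near $\lambda$ satisfies
\begin{equation}\label{eq_vanish}
\int_{\text{near }\lambda}\frac{|F(z)|^2}{|z-\lambda|^{2m^+(\lambda)}}\,dV<\infty\quad\Longrightarrow\quad J_\lambda F=0.
\end{equation}

A smooth function is \emph{admissible} if it is holomorphic on every $B_\lambda$. There is a smooth map of $\bC^n$, with bounded derivative and at bounded distance from the identity, that collapses each $B_\lambda$ to $\lambda$. By composing with it, we may and do take all cut-off functions and partitions of unity at a large scale $R$ to be constant on each $B_\lambda$, with gradients $\lesssim1/R$.

\begin{lemma}\label{lem_correct}
There is $\varepsilon_0>0$, depending only on the lower bound for $dd^c\phi$, with the following property. Suppose that for each $a$ of finite norm there is an admissible $G$ with
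\[
JG=a,\qquad\norm{G}_\phi\leq C_1\norm a_\phi,\qquad\norm{\dbar G}_\phi\leq\varepsilon_0\norm a_\phi.
\]
Then $(\Lambda,m)$ is interpolating for $\fock\phi$, with constant $2C_1+1$.
\end{lemma}

\begin{proof}
For small $\varepsilon_0$, H\"ormander's estimate solves $\dbar v=\dbar G$ with $\norm v_\phi\leq\frac12\norm a_\phi$. The function $f=G-v$ is entire and $v$ is admissible. Hence $\norm{a-Jf}_\phi=\norm{Jv}_\phi\leq\frac12\norm a_\phi$. Iterate and sum.
\end{proof}

The next lemma is responsible for the strict inequalities in Theorems A and B. For $m=1$, compare \cite{GHOR}.

\begin{lemma}\label{lem_stable}
If $(\Lambda,m)$ is interpolating or sampling for $\fock\phi$, there is $\varepsilon>0$ such that the following holds, with uniform constants, for all $p\in C^2$ with $-\varepsilon\beta\leq dd^cp\leq\varepsilon\beta$.
\begin{enumerate}
\item[(i)] In the interpolating case, $(\Lambda,m)$ is interpolating for $\fock{\phi+p}$.
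\item[(ii)] In the sampling case, every compactly supported admissible $G$ satisfies
\begin{equation}\label{eq_apriori}
\norm G_{\phi+p}\lesssim\norm{JG}_{\phi+p}+\norm{\dbar G}_{\phi+p}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be large and $\varepsilon=R^{-2}$. Take a partition of unity $\{\chi_j\}$ subordinate to balls $B(z_j,R)$, where the balls $B(z_j,2R)$ have bounded overlap. By Lemma \ref{lem_local}, $|p-2\re h_j|\lesssim1$ on $B(z_j,2R)$ for some holomorphic $h_j$. On that ball, multiplication by $e^{h_j}$ takes $\phi$-norms of functions and jets to equivalent $(\phi+p)$-norms.

(i) Given $a$, let $f_j\in\fock\phi$ interpolate, with norm control, the jets $e^{-h_j}a_\lambda$ for $\lambda\in B(z_j,R)$ and zero jets elsewhere. Then $G=\sum_j\chi_je^{h_j}f_j$ is admissible and $JG=a$. Moreover $\norm G_{\phi+p}\lesssim\norm a_{\phi+p}$ and $\norm{\dbar G}_{\phi+p}\lesssim R^{-1}\norm a_{\phi+p}$. Lemma \ref{lem_correct} applies if $R$ is large.

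(ii) For $p=0$, solve $\dbar v=\dbar G$ and apply the sampling inequality to $G-v$. For general $p$, apply the case $p=0$ to each $\chi_je^{-h_j}G$ and add the squares. This gives \eqref{eq_apriori} with an extra term $R^{-1}\norm G_{\phi+p}$ on the right, which is absorbed if $R$ is large.
\end{proof}

\section{Plurisubharmonic minorants}\label{sec_min}

We use the Bedford--Taylor theory of the operator $(dd^c)^n$; see \cite{BT,GZ}. The facts we need, for a ball $B=B(z,R)$, are the following.
\begin{enumerate}
\item[(P1)] Wedge products of currents $dd^cv$ converge weakly when the continuous psh functions $v$ converge locally uniformly.
\item[(P2)] If $v_1,v_2$ are bounded psh functions and $\liminf(v_1-v_2)\geq0$ at $\partial B$, then $\int_{\{v_1<v_2\}}(dd^cv_2)^n\leq\int_{\{v_1<v_2\}}(dd^cv_1)^n$.
\item[(P3)] Let $q$ be continuous on $\overline B$, and suppose that its largest psh minorant $u$ satisfies $q-u\to0$ at $\partial B$. Then $u$ is continuous \cite{Walsh}, and $(dd^cu)^n=0$ on $\{u<q\}$.
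\item[(P4)] Let $\Capa(E):=\sup\{\int_E(dd^cv)^n: v\text{ psh on }B,\ 0\leq v\leq1\}$. Then every Borel set $E\subset B(z,R/2)$ satisfies $|E|\leq C_nR^{2n}\exp(-c_n\Capa(E)^{-1/n})$; see \cite{ACKPZ} and rescale.
\end{enumerate}

We first pass from curves to Monge--Amp\`ere currents.

\begin{lemma}\label{lem_crofton}
Let $U$ be continuous and psh on a ball $B$, and let $\theta$ be a continuous real $(1,1)$-form with compact support in $B$. If $\int_X\theta\geq0$ for every smooth algebraic curve $X$, then $\int\theta\wedge(dd^cU)^{n-1}\geq0$.
\end{lemma}

\begin{proof}
Let $n\geq2$, as there is nothing to prove for $n=1$. By Demailly's approximation theorem \cite[Proposition 3.1]{Dem2}, near the support of $\theta$ the function $U$ is a uniform limit of functions $k^{-1}\log\sum_{j=0}^N|P_j|^2$ with $P_j$ holomorphic on $B$. We may take the $P_j$ to be polynomials, with $P_0$ a small non-zero constant and $N\geq n$. By (P1), it suffices to treat $U=\log\sum_j|P_j|^2$.

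In that case $dd^cU$ is the pull-back of the Fubini--Study form under $P:\bC^n\to\mathbb P^N$. By Crofton's formula, $(dd^cU)^{n-1}$ is the average of the currents of integration on $P^{-1}(H)$, over the linear subspaces $H$ of codimension $n-1$. By Bertini's theorem, almost every $P^{-1}(H)$ is empty or a smooth algebraic curve.
\end{proof}

The following proposition is the main step of the article. It is essential that its constants do not depend on an upper bound for $dd^cq$.

\begin{prop}\label{prop_key}
Let $M\geq1$ and $M',\varepsilon,K>0$. Let $q\in C^\infty(\bC^n)$, set $\omega:=dd^cq+M\beta$, and assume that
\begin{enumerate}
\item[(a)] $\omega\geq\beta$, and $\int_{B(z,1)}\omega^n\leq M'$ for all $z$;
\item[(b)] $\int_\Sigma dd^cq\geq\varepsilon\int_\Sigma\beta-K|\partial\Sigma|$ for every piece of curve $\Sigma$.
\end{enumerate}
Then, for all $z\in\bC^n$ and $R\geq2$, there is a psh function $u\leq q$ on $B(z,R)$ such that
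\[
\int_{B(z,R/2)}e^{q-u}\,dV\leq R^A,
\]
where $A$ depends only on $n,M,M',\varepsilon,K$.
\end{prop}

\begin{proof}
We take $z=0$ and write $B=B(0,R)$. In this proof, constants depend only on $n,M,M',\varepsilon,K$. Let $\varepsilon_1:=\varepsilon/(M+\varepsilon)$. Multiplying (b) by $1-\varepsilon_1$ and adding $\varepsilon_1\int_\Sigma dd^cq$ to both sides, we get
\begin{equation}\label{eq_b}
\int_\Sigma dd^cq\geq\varepsilon_1\int_\Sigma\omega-K|\partial\Sigma|.
\end{equation}

\noindent{\bf Step 1.} \emph{(The envelope and the test current).}
Let $u$ be the largest psh minorant of $q$ on $B$, and set
\[
W:=q-u,\qquad\tilde q:=q+M|w|^2.
\]
The function $\tilde q-MR^2$ is a psh minorant of $q$, so
\begin{equation}\label{eq_W}
0\leq W\leq M(R^2-|w|^2).
\end{equation}
By (P3), $u$ is continuous and $\Theta:=dd^cu$ satisfies $\Theta^n=0$ on $\{W>0\}$. Define
\[
\eta:=\frac{\varepsilon_1}{2n},\qquad S:=(\Theta+\eta\omega)^{n-1},\qquad\mu:=\omega\wedge S.
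\]
On $\{W>0\}$ we have
\[
\Theta\wedge S=\sum_{k=1}^{n-1}\binom{n-1}{k}\eta^k\,\Theta^{n-k}\wedge\omega^k,\qquad
\eta\mu=\sum_{k=1}^{n}\binom{n-1}{k-1}\eta^k\,\Theta^{n-k}\wedge\omega^k.
\]
Comparing coefficients gives $\Theta\wedge S\leq(n-1)\eta\mu$ there. Therefore
\begin{equation}\label{eq_small}
\Theta\wedge S\leq\frac{\varepsilon_1}2\,\mu\quad\text{and}\quad(\Theta+\eta\omega)^n\leq\mu\qquad\text{on }\{W>0\}.
\end{equation}
By \eqref{eq_W}, the psh function $2\tilde q-MR^2+|w|^2-R^2$ is smaller than $u+\tilde q$ in $B$, and the two agree on $\partial B$. Hence (P2) and (a) give
\begin{equation}\label{eq_mass}
\mu(B)\leq\int_B(\Theta+\omega)^n\leq\int_B(2\omega+\beta)^n\lesssim R^{2n}.
\end{equation}

\noindent{\bf Step 2.} \emph{(The hypothesis on the superlevel sets of $W$).}
Let $F$ be a smooth non-decreasing function that vanishes on $(-\infty,1]$. Let $u_k\geq u$ be smooth psh regularizations of $u$, and put $W_k:=q-u_k\leq W$. By \eqref{eq_W}, the functions $F(W_k)$ are supported in a fixed compact subset of $B$.

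Let $X$ be a smooth algebraic curve with area measure $d\sigma=\pi\beta$. By Sard's theorem, $X\cap\{W_k\geq s\}$ is empty or a piece of curve for almost every $s>1$. We apply \eqref{eq_b} to it and integrate against $F'(s)\,ds$. The coarea formula yields
\[
\varepsilon_1\int_XF(W_k)\,\omega\leq\int_XF(W_k)\,dd^cq+K\int_XF'(W_k)\,|\nabla_XW_k|\,d\sigma.
\]
Since $q=u_k+W_k$, integration by parts gives
\[
\int_XF(W_k)\,dd^cq=\int_XF(W_k)\,dd^cu_k-\frac1{4\pi}\int_XF'(W_k)\,|\nabla_XW_k|^2\,d\sigma.
\]
As $Kx-x^2/(4\pi)\leq\pi K^2$ for all $x$, and $\beta\leq\omega$, we conclude that
\[
\varepsilon_1\int_XF(W_k)\,\omega\leq\int_XF(W_k)\,dd^cu_k+\pi^2K^2\int_XF'(W_k)\,\omega.
\]
By Lemma \ref{lem_crofton} with $U=u+\eta\tilde q$, the same inequality holds with integration over $X$ replaced by integration against $S$. Let $k\to\infty$, using (P1), and then apply \eqref{eq_small}. With $b:=2\pi^2K^2/\varepsilon_1$, the result is
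\begin{equation}\label{eq_energy}
\int F(W)\,d\mu\leq b\int F'(W)\,d\mu.
\end{equation}

\noindent{\bf Step 3.} \emph{(Exponential decay).}
Choose $F$ so that $F(s)=e^{s/(2b)}$ for $s\geq2$. Then $bF'=F/2$ on $[2,\infty)$, and \eqref{eq_energy} gives $\int_{\{W\geq2\}}e^{W/(2b)}\,d\mu\lesssim\mu(B)$. By \eqref{eq_mass},
\begin{equation}\label{eq_decay}
\mu(\{W>s\})\lesssim R^{2n}e^{-s/(2b)},\qquad s\geq2.
\end{equation}

\noindent{\bf Step 4.} \emph{(From $\mu$ to Lebesgue measure).}
Let $v$ be psh on $B$ with $0\leq v\leq1$, let $s\geq2$, and put $\tilde u:=u+M|w|^2$. The set $E:=\{\tilde u<\tilde q+v-s-1\}$ contains $\{W>s+1\}$ and is contained in $\{W>s\}\Subset B$. We have $dd^c\tilde u\leq(M/\eta)(\Theta+\eta\omega)$. So (P2) and \eqref{eq_small} give
\[
\int_{\{W>s+1\}}(dd^cv)^n\leq\int_E\big(dd^c(\tilde q+v)\big)^n\leq\int_E(dd^c\tilde u)^n\lesssim\mu(\{W>s\}).
\]
Let $s_0:=2+4nb\log R$. By \eqref{eq_decay}, $\Capa(\{W>s_0+1+x\})\lesssim e^{-x/(2b)}$ for $x\geq0$. Then (P4) gives
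\[
\big|\{W>s_0+1+x\}\cap B(0,R/2)\big|\lesssim R^{2n}\exp\big(-c\,e^{x/(2bn)}\big).
\]
Integrating against $e^x\,dx$, we obtain $\int_{B(0,R/2)}e^W\,dV\lesssim R^{2n}e^{s_0}\lesssim R^{2n+4nb}$.
\end{proof}

\section{Sufficient conditions for interpolation and sampling}\label{sec_suf}

\subsection{Interpolation}

For $\delta>0$ define
\[
\ell_\delta(z):=\log\frac{|z|^2}{\delta^2}+1-\frac{|z|^2}{\delta^2}\quad\text{if }|z|<\delta,\qquad\ell_\delta(z):=0\quad\text{otherwise}.
\]
This function is non-positive and of class $C^1$ away from the origin. It satisfies $dd^c\ell_\delta\geq-\delta^{-2}1_{B(0,\delta)}\beta$.

\begin{prop}\label{prop_int_suf}
If $D^+_\phi(\Lambda,m^+)<1$, then $(\Lambda,m)$ is interpolating for $\fock\phi$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1.} \emph{(Singular weights on large balls).}
In this proof $\nu_\delta$ is formed with the multiplicities $m^+$. Choose $\delta<\rho/4$ and $t'<t<1$ such that the inner upper limit in \eqref{eq_upper} is less than $t'$. Then $\int_\Sigma\nu_\delta\beta\leq t'\int_\Sigma dd^c\phi$ whenever $|\partial\Sigma|/|\Sigma|$ is small. For all other pieces, $\int_\Sigma\nu_\delta\beta\lesssim|\Sigma|\lesssim|\partial\Sigma|$. Hence there are $\varepsilon,K>0$ such that the bounded form $\theta:=t\,dd^c\phi-\nu_\delta\beta$ satisfies
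\begin{equation}\label{eq_theta}
\int_\Sigma\theta\geq\varepsilon\int_\Sigma\beta-K|\partial\Sigma|
\end{equation}
for all pieces of curves. The function
\[
q:=t\phi+\sum_{\lambda\in\Lambda}m^+(\lambda)\,\ell_\delta(\cdot-\lambda)
\]
satisfies $q\leq t\phi$ and $dd^cq\geq\theta$.

Let $q_k$ and $\phi_k$ be the convolutions of $q$ and $\phi$ with a smooth approximate identity supported in $B(0,\delta)$. We check that the $q_k$ satisfy the hypotheses of Proposition \ref{prop_key} uniformly in $k$, with $M=1+\sup\nu_\delta$. Translates of pieces of curves are pieces of curves, so averaging \eqref{eq_theta} gives (b). Clearly $\omega_k:=dd^cq_k+M\beta\geq\beta$. Finally, $q_k=t\phi_k$ outside compact subsets of the balls $B_\lambda$. Thus $\omega_k\lesssim\beta$ outside these balls, while Stokes' theorem gives
\[
\int_{B_\lambda}\omega_k^n=\int_{B_\lambda}(t\,dd^c\phi_k+M\beta)^n\lesssim1.
\]

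Fix $\lambda\in\Lambda$ and a large $R$. Proposition \ref{prop_key} provides psh functions $u_k\leq q_k$ on $B(\lambda,R)$ with $\int_{B_\lambda}e^{q_k-u_k}\leq R^A$. They are uniformly bounded above, and no subsequence tends to $-\infty$ locally uniformly. So a subsequence converges almost everywhere to a psh function $u$. By Fatou's lemma,
\begin{equation}\label{eq_u}
u\leq q\ \text{ a.e. on }B(\lambda,R),\qquad\int_{B_\lambda}e^{q-u}\,dV\leq R^A.
\end{equation}

\noindent{\bf Step 2.} \emph{(Interpolation of one jet).}
Fix $\gamma>0$ with $(1-t)\,dd^c\phi\geq2\gamma\beta$, and let
\[
\Phi:=u+(1-t)\phi-\gamma r_\lambda.
\]
Then $dd^c\Phi\geq\gamma\beta$ and $\Phi\leq\phi-\gamma|z-\lambda|$. Let $g$ represent a given jet $a_\lambda$, with $\int_{B_\lambda}|g|^2e^{-\phi}\leq2|a_\lambda|_\phi^2$. Let $\chi$ be a cut-off that equals $1$ on $B(\lambda,\rho/4)$ and is supported in $B(\lambda,\rho/2)$. On the support of $\dbar\chi$ we have $q=t\phi$ and $|g|^2e^{-\phi}\lesssim|a_\lambda|^2_\phi$. By \eqref{eq_u} and H\"ormander's estimate, $\dbar v=g\,\dbar\chi$ has a solution on $B(\lambda,R)$ with
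\[
\int|v|^2e^{-\Phi}\,dV\lesssim R^A|a_\lambda|^2_\phi.
\]
Since $u\leq q$, \eqref{eq_vanish} shows that $v$ has zero jets at all points of $\Lambda\cap B(\lambda,R)$. Thus the holomorphic function $F_\lambda:=\chi g-v$ has the jet $a_\lambda$ at $\lambda$ and zero jets at the other points. Moreover,
\begin{equation}\label{eq_F}
\int_{B(\lambda,R)}|F_\lambda|^2e^{-\phi+\gamma|z-\lambda|}\,dV\lesssim R^A|a_\lambda|^2_\phi.
\end{equation}

\noindent{\bf Step 3.} \emph{(Patching).}
Let $\chi_\lambda$ be a cut-off that equals $1$ on $B(\lambda,R/2)$ and is supported in $B(\lambda,R)$. The function $G:=\sum_\lambda\chi_\lambda F_\lambda$ is admissible and $JG=a$. At each point, $\lesssim R^{2n}$ terms are non-zero. So \eqref{eq_F} gives
\[
\norm G^2_\phi\lesssim R^{A+2n}\norm a_\phi^2,\qquad\norm{\dbar G}_\phi^2\lesssim R^{A+2n}e^{-\gamma R/2}\norm a^2_\phi.
\]
For large $R$, Lemma \ref{lem_correct} finishes the proof.
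\end{proof}

\subsection{Sampling}

\begin{prop}\label{prop_samp_suf}
If $D^-_\phi(\Lambda,m)>1$, then $(\Lambda,m)$ is sampling for $\fock\phi$.
\end{prop}

\begin{proof}
There are $R,\eta>0$ such that every $z$ is the center of a disc $\xi$ in $B(z,R)$ with $N(\xi)\geq T_\phi(\xi)+2\eta$. Here $R$ is fixed, and constants may depend on it. Let $F$ be holomorphic on $B(z,R)$, with zero jets at the points of $\Lambda$. Jensen's formula for $F\circ\xi$ gives
\begin{equation}\label{eq_jensen}
|F(z)|e^{-\phi(z)/2}\leq e^{-\eta}\sup_{B(z,R)}|F|e^{-\phi/2}.
\end{equation}

Let $f\in\fock\phi$. The function $p:=|f|e^{-\phi/2}$ is bounded. Set
\[
j(z):=\max\{|J_\lambda f|_\phi:\lambda\in\Lambda\cap B(z,R)\}.
\]
Write $\phi=2\re h+O(1)$ on $B(z,R+1)$. The points of $\Lambda\cap B(z,R)$ are separated and bounded in number. Hermite interpolation therefore gives a polynomial $P$ with the same jets as $fe^{-h}$ at these points, and with $|P|\lesssim j(z)$ on $B(z,R)$. Applying \eqref{eq_jensen} to $F=f-Pe^h$, we get
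\[
p(z)\leq e^{-\eta}\sup_{B(z,R)}p+Cj(z).
\]
Since $p$ is bounded, iteration yields
\[
p(z)\lesssim\sum_{\lambda\in\Lambda}e^{-\eta|z-\lambda|/R}\,|J_\lambda f|_\phi.
\]
By Schur's test, $\norm f_\phi\lesssim\norm{Jf}_\phi$.
\end{proof}

\section{Necessary conditions for interpolation and sampling}\label{sec_nec}

\subsection{Interpolation}

We first show that a singular weight bounds the density along all curves.

\begin{lemma}\label{lem_smooth}
Suppose that there is a singular weight for $(\Lambda,m,\phi)$. Then, for every $\kappa<1$ and all sufficiently small $\delta$, there is $\psi\in C^2(\bC^n)$ such that $\psi$, $\nabla\psi$ and $dd^c\psi$ are bounded, and
\begin{equation}\label{eq_psi}
dd^c(\phi+\psi)\geq\kappa\,\nu_\delta\,\beta.
\end{equation}
Consequently, $D^+_\phi(\Lambda,m)\leq1$.
\end{lemma}

\begin{proof}
Let $u$ be the singular weight and $0<\kappa<1$. On each $B(\lambda,3\rho)$, replace $u$ by
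\[
\max\big\{u,\ \phi+\kappa\,m(\lambda)\log|z-\lambda|^2-C_1\big\}.
\]
By \eqref{eq_sing}, if $C_1$ is large this changes nothing outside the balls $B(\lambda,2\rho)$. We thus obtain a psh function $u_1$ on $\bC^n$. Since $\kappa<1$, \eqref{eq_sing} also shows that the maximum equals its second entry on $B(\lambda,\delta_0)$, for some $\delta_0\in(0,\rho)$ independent of $\lambda$. For $\delta<\delta_0$, set
\[
u_2:=u_1-\kappa\sum_{\lambda\in\Lambda}m(\lambda)\,\ell_\delta(\cdot-\lambda).
\]
The function $\log|z|^2-\ell_\delta(z)$ is psh, and equals $|z|^2/\delta^2$ plus a constant on $B(0,\delta)$. Hence $u_2-\phi$ is bounded and $dd^cu_2\geq\kappa\nu_\delta\beta$.

Let $\chi$ be a radial mollifier supported in $B(0,(1-\kappa)\delta)$, and put $\psi:=u_2*\chi-\phi$. Then $dd^c(\phi+\psi)\geq\kappa^3\nu_{\kappa\delta}\beta$. We have $\psi=(u_2-\phi)*\chi+(\phi*\chi-\phi)$. The last term is the convolution of the bounded function $\Delta\phi$ with a compactly supported kernel in $W^{1,1}$, so $\psi$ has the stated bounds. Renaming $\kappa$ and $\delta$ gives \eqref{eq_psi}.

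Finally, \eqref{eq_psi} and Stokes' theorem give
\[
\kappa\,\mathcal N_\delta(\Sigma)\leq\int_\Sigma dd^c\phi+\int_{\partial\Sigma}d^c\psi\leq\int_\Sigma dd^c\phi+C_{\delta,\kappa}|\partial\Sigma|.
\]
Therefore $D^+_\phi(\Lambda,m)\leq1/\kappa$ for every $\kappa<1$.
\end{proof}

\begin{prop}\label{prop_int_nec}
If $(\Lambda,m)$ is interpolating for $\fock\phi$, then there is a singular weight for $(\Lambda,m,t\phi)$ for some $t<1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_stable}, there are $t<1$ and $\gamma>0$ such that $(\Lambda,m)$ is interpolating for the weights $\phi_z:=t\phi-\gamma r_z$, uniformly in $z$. Let $\{e_j\}$ be an orthonormal basis of $\mathcal Z:=\{f\in\fock{t\phi}:Jf=0\}$, and define
\[
u(z):=\log\sum_j|e_j(z)|^2=\sup\big\{\log|f(z)|^2:\ f\in\mathcal Z,\ \norm f_{t\phi}\leq1\big\}.
\]
The upper bounds in \eqref{eq_sing} follow from Lemma \ref{lem_local} and Schwarz's lemma. It remains to bound $u(z)$ from below when $z$ is at distance at least $2\rho$ from $\Lambda$.

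The standard lower bound for the Bergman kernel \cite{Lin} gives an entire function $P$ with $|P(z)|^2=e^{t\phi(z)}$ and $\norm P_{\phi_z}\lesssim1$. On $B_\lambda$, define
\[
b_{\lambda,j}(w):=\frac{\overline{\lambda_j-z_j}}{\sum_k(w_k-z_k)\overline{(\lambda_k-z_k)}},\qquad j=1,\dots,n.
\]
The denominator has modulus at least $\rho|\lambda-z|$, so $|b_{\lambda,j}|\leq1/\rho$. Also, $\sum_j(w_j-z_j)b_{\lambda,j}(w)=1$. Choose $Q_j$ with $J_\lambda Q_j=J_\lambda(Pb_{\lambda,j})$ for all $\lambda$ and $\norm{Q_j}_{\phi_z}\lesssim1$. Then
\[
f(w):=P(w)-\sum_{j=1}^n(w_j-z_j)Q_j(w)
\]
satisfies $Jf=0$ and $f(z)=P(z)$. The factor $e^{\gamma r_z}$ in the $\phi_z$-norm absorbs the linear factors, so $\norm f_{t\phi}\lesssim1$. Hence $u(z)\geq t\phi(z)-C$.
\end{proof}

\subsection{Sampling}

We use the disc formula for the Lelong functional \cite{Pol,LS}. Let $\Omega\subset\bC^k$ be a domain, let $a:\Omega\to[0,\infty)$ be any function, and set
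\[
G(x):=\inf_{\Xi}\sum_{|\zeta|<1}a(\Xi(\zeta))\ord_\zeta(\Xi)\log|\zeta|^2,
\]
where $\Xi$ runs over the discs in $\Omega$ centered at $x$. Then $G$ is psh or identically $-\infty$, and $G\leq a(x)\log|\cdot-x|^2+O(1)$ near each $x\in\Omega$.

\begin{lemma}\label{lem_disc}
Suppose that $D^-_\phi(\Lambda,m)<t$. Then, for every $R\geq t$, there are a point $z$ and a psh function $u$ on $B(z,R)$ such that $u\leq t\phi$, $u(z)\geq t\phi(z)-1$, and
\[
u(w)\leq m(\lambda)\log|w-\lambda|^2+O(1)\quad\text{near each }\lambda\in\Lambda\cap B(z,R).
\]
\end{lemma}

\begin{proof}
By \eqref{eq_lower}, there is $z$ such that $N(\xi)\leq tT_\phi(\xi)+1$ for all discs in $B(z,R)$ centered at $z$. Extend $m$ by zero outside $\Lambda$, and apply the disc formula to
\[
\Omega:=\{(w,y)\in B(z,R)\times\bC:\ |y|^2e^{t\phi(w)}<1\},\qquad a(w,y):=m(w)+1_{\{y=0\}}.
\]
Fix $y_0\neq0$ so small that $B(z,R)\times\{y_0\}\subset\Omega$, and put $u(w):=G(w,y_0)-\log|y_0|^2$. This function has the required poles. M\"obius maps into the vertical fibers of $\Omega$ show that $u\leq t\phi$.

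Let $\Xi=(\xi,g)$ be a disc in $\Omega$ centered at $(z,y_0)$. At each point, the order of $\Xi$ is at most that of $\xi$ and at most that of $g$. By Jensen's formula for $g$, the sum that defines $G$ is at least
\[
-N(\xi)+\log|y_0|^2-\int_0^1\log|g(e^{2\pi is})|^2\,ds\ \geq\ \log|y_0|^2+t\phi(z)+tT_\phi(\xi)-N(\xi).
\]
Hence $u(z)\geq t\phi(z)-1$.
\end{proof}

\begin{prop}\label{prop_samp_nec}
If $(\Lambda,m)$ is sampling for $\fock\phi$, then $D^-_\phi(\Lambda,m^+)>1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_stable}, \eqref{eq_apriori} holds for the weight $s\phi$ for some $s>1$. Suppose that $D^-_\phi(\Lambda,m^+)\leq1$. Fix $t\in(1,s)$ and $\gamma>0$ with $(s-t)\,dd^c\phi\geq\gamma\beta$. For large $R$, let $z$ and $u$ be given by Lemma \ref{lem_disc} for the multiplicities $m^+$.

Apply the Ohsawa--Takegoshi theorem with $\Phi:=u+(s-t)\phi-\gamma r_z$. We obtain a holomorphic function $F$ on $B(z,R)$ with $|F(z)|^2=e^{s\phi(z)}$ and
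\[
\int_{B(z,R)}|F|^2e^{-s\phi+\gamma|w-z|}\,dV\leq\int_{B(z,R)}|F|^2e^{-\Phi}\,dV\lesssim R^{2n}.
\]
By \eqref{eq_vanish}, $F$ has zero jets on $\Lambda\cap B(z,R)$. Let $\chi$ be a cut-off that equals $1$ on $B(z,R/2)$ and is supported in $B(z,R)$. Then $\chi F$ is admissible, and
\[
J(\chi F)=0,\qquad\norm{\chi F}_{s\phi}\gtrsim1,\qquad\norm{\dbar(\chi F)}^2_{s\phi}\lesssim R^{2n}e^{-\gamma R/2}.
\]
This contradicts \eqref{eq_apriori} when $R$ is large.
\end{proof}

\section{Proof of the main results}\label{sec_main}

\begin{proof}[Proof of Theorem A]
The first statement is Proposition \ref{prop_int_suf}. If $(\Lambda,m)$ is interpolating, Proposition \ref{prop_int_nec} and Lemma \ref{lem_smooth} give $D^+_{t\phi}(\Lambda,m)\leq1$ for some $t<1$. That is, $D^+_\phi(\Lambda,m)\leq t<1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Combine Propositions \ref{prop_samp_suf} and \ref{prop_samp_nec}.
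\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Since $km+n-1\leq(k+n-1)m$, we have
\[
D^+_{k\phi}(\Lambda,km+n-1)\leq\frac{k+n-1}{k}\,D^+_\phi(\Lambda,m).
\]
So, by Theorem A, (i) implies (ii) for all large $k$. If (ii) holds for one $k$, Proposition \ref{prop_int_nec} gives a singular weight for $(\Lambda,km,tk\phi)$, and dividing it by $k$ proves (iii). Finally, (iii) implies (i) by Lemma \ref{lem_smooth}.
\end{proof}

\begin{proof}[Proof of Theorem C]
Write $b:=b^-(\Lambda)$. Choose $d>d^+(\Lambda)$, $t>\alpha/m$ and $\kappa<1$ such that
\begin{equation}\label{eq_choice}
\kappa^{n-1}b>n!\,t\,d^{n-1}.
\end{equation}
By Theorem B it suffices to show that $d^-(\Lambda)\geq t$. Suppose that this fails.

We work with multiplicity one. Corollary \ref{coro} and Lemma \ref{lem_smooth} give $\delta<\rho$ and a bounded function $\psi$ such that the form $\omega:=d\pi\beta+dd^c\psi$ is bounded and $\omega\geq\kappa\nu_\delta\beta$. The construction shows that $\psi$ is smooth, because the weight is quadratic. For every large $R$, Lemma \ref{lem_disc} gives a point $z$ and a psh function $u$ on $B(z,R)$ with Lelong numbers at least one on $\Lambda$. After subtracting a pluriharmonic function, we have $u(w)\leq t\pi|w-z|^2$ and $u(z)\geq-1$. Put
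\[
\tau(r):=\int_{B(z,r)}dd^cu\wedge\beta^{n-1},\qquad 0<r<R.
\]

For $B(\lambda,\delta)\subset B(z,R)$, the monotonicity of Lelong's ratio gives
\[
\int_{B(\lambda,\delta)}dd^cu\wedge\omega^{n-1}\geq\frac{\kappa^{n-1}}{\delta^{2n-2}}\int_{B(\lambda,\delta)}dd^cu\wedge\beta^{n-1}\geq\kappa^{n-1}.
\]
Let $r$ be large. Let $\chi$ be a cut-off that equals $1$ on $B(z,r-\sqrt r)$, is supported in $B(z,r)$, and has second derivatives $\lesssim1/r$. We have $\omega^{n-1}-(d\pi\beta)^{n-1}=dd^c\psi\wedge\Psi$ for a bounded closed form $\Psi$. Integrating by parts,
\begin{align*}
\kappa^{n-1}\,\#\big(\Lambda\cap B(z,r-\sqrt r-1)\big)&\leq\int\chi\,dd^cu\wedge\omega^{n-1}\\
&\leq(d\pi)^{n-1}\tau(r)+\int\psi\,dd^c\chi\wedge dd^cu\wedge\Psi\\
&\leq\big((d\pi)^{n-1}+C/r\big)\,\tau(r).
\end{align*}
A ball of radius $r$ has volume $\pi^nr^{2n}/n!$. So, by \eqref{eq_choice}, there are $t_1>t$ and $r_0$, independent of $R$, such that $\tau(r)\geq t_1\pi r^{2n}$ for $r_0\leq r<R$. Jensen's formula for the spherical means of $u$ now gives
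\[
t\pi R^2+1\geq2\int_0^R\frac{\tau(r)}{r^{2n-1}}\,dr\geq t_1\pi(R^2-r_0^2).
\]
This is false for large $R$.
\end{proof}

\appendix
\section{Optimality of the conditions}\label{sec_opt}

We take $\phi=\alpha\pi|z|^2$ and a constant multiplicity $m$. Two examples show that no constant in \eqref{eq_intro_int}, \eqref{eq_intro_samp} or \eqref{eq_intro_vol} can be improved.

\subsection{The Gaussian integers}

Let $\Lambda=(\bZ+i\bZ)^n$. For $n=1$ and multiplicity $k$, this set is interpolating exactly when $\alpha>k$, and sampling exactly when $\alpha<k$ \cite{BS}. Taking tensor products and restricting to a coordinate axis, we see that in every dimension $(\Lambda,m)$ is interpolating exactly when $\alpha>m$.

Let $k=\lceil m/n\rceil$. If $\alpha<k$, tensor products show that the derivatives of order less than $k$ in each variable give a sampling inequality. These derivatives have total order at most $n(k-1)<m$, so $(\Lambda,m)$ is sampling. If $\alpha>k$, the product $\prod_j\sigma(z_j)^k$ of Weierstrass functions belongs to $\fock\phi$ and vanishes to order $nk\geq m$ on $\Lambda$. Then $(\Lambda,m)$ is not sampling.

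Letting $m\to\infty$ in \eqref{eq_intro_int} and \eqref{eq_intro_samp}, we find $d^+=1$ and $d^-=1/n$. The necessary condition in Theorem A is therefore sharp for every $m$. The necessary condition in Theorem B is sharp for every $m\equiv1\pmod n$, and in particular for $m=1$.

\subsection{Complete intersections}

On the torus $X=\bC^n/(\bZ+i\bZ)^n$, let $L$ be the cube of the product principal polarization. It is very ample, and its sections are entire functions $\theta$ for which $|\theta|^2e^{-3\pi|z|^2}$ is periodic. Generic sections $\theta_1,\dots,\theta_n$ meet transversally in $3^nn!$ points of $X$. Let $\Lambda\subset\bC^n$ be their common zero set. Then $b^-=3^nn!$. The function $\log\sum_j|\theta_j|^2$ is a singular weight for $(\Lambda,1,3\pi|z|^2)$, so $d^+\leq3$ by Lemma \ref{lem_smooth}.

We claim that $(\Lambda,m)$ is not interpolating for $\alpha=3(m+n-1)$. Otherwise, fix $\lambda_0\in\Lambda$ and apply Lemma \ref{lem_stable} with $p=-\gamma r_0$. This gives a function $f$ with the jet of $\theta_1^{m-1}$ at $\lambda_0$ and zero jets at the other points, such that $|f|e^{-\phi/2}$ decays exponentially. Sum $f$ over the lattice action that defines $L^{m+n-1}$. The result is a section $s$ of that bundle with the corresponding jets on $X$. The meromorphic form
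\[
\frac{s\,dz_1\wedge\dots\wedge dz_n}{\theta_1^m\,\theta_2\cdots\theta_n}
\]
on $X$ then has exactly one non-zero local residue, as one sees in the coordinates $\theta_1,\dots,\theta_n$. This contradicts the global residue theorem \cite[Chapter 5]{GH}.

By Theorem A it follows that $d^+=3$. So the sufficient condition in that theorem fails when equality holds, for every $m$.

Theorem C shows that $(\Lambda,m)$ is sampling for $\alpha<3m$. For $\alpha>3m$ it is not, because $\theta_1^m\in\fock\phi$. Letting $m\to\infty$ in \eqref{eq_intro_samp} gives $d^-=3$. Hence Theorem C and the sufficient condition in Theorem B are also sharp for every $m$.

\end{document}
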